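\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\lebe}{\operatorname{L}}
\newcommand{\sobo}{\operatorname{W}}
\newcommand{\hold}{\operatorname{C}}
\newcommand{\Hs}{\operatorname{H}}
\newcommand{\ball}{\operatorname{B}}

\begin{document}
\title[Optimal regularity of $p$-minimisers]{Constant Rank Operators and the Optimal Regularity of $p$-Minimisers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J47, 35B65, 49N60, 47D06}
\keywords{Constant rank operators, singular sets, $p$-Stokes system, Stroock--Varopoulos inequality, singular minimisers.}

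\begin{abstract}
We determine the Sobolev regularity shared by the local minimisers of $\int(\mu^2+|\A u|^2)^{p/2}$ for all constant rank operators $\A$. The classical exponent $2$ is replaced by $s_p=1+\min\{p,p'\}$, and for $\mu>0$ the singular set has dimension at most $n-s_p$. The Sobolev exponent is optimal: for every $p\neq2$ and $n\geq3$ we construct first order elliptic operators whose minimisers have unbounded gradients, with rates arbitrarily close to the critical one. The main tool is a Stroock--Varopoulos inequality beyond order two. It also shows that, for $p\neq2$, the semigroup $e^{-t(-\Delta)^{s/2}}$ is contractive on $\lebe^p$ exactly when $s\leq s_p$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The energy densities of power-law fluids and of many nonlinearly elastic solids are $p$-th powers of a Euclidean norm. The norm is applied to a differential expression such as the symmetric gradient $\varepsilon(u)=\frac12(Du+Du^\top)$, possibly weighted by an elasticity tensor; see \cite{CFI,FS}. This paper identifies how much regularity such a structure enforces.

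Let $V,W$ be finite dimensional Euclidean spaces, let $m\geq1$, and consider
\begin{equation}\label{eq:form}
\A u=\sum_{|\alpha|=m}\A_\alpha\partial^\alpha u,\qquad \A[\xi]=\sum_{|\alpha|=m}\xi^\alpha\A_\alpha,\qquad \A_\alpha\in\mathscr L(V;W).
\end{equation}
The operator $\A$ has \emph{constant rank} if the rank of $\A[\xi]$ is the same for all $\xi\in\R^n\setminus\{0\}$. It is \emph{elliptic} if all these maps are injective. For $1<p<\infty$, $\mu\geq0$ and an open set $\Omega\subset\R^n$, put
\begin{equation}\label{eq:F}
\mathscr F[u;\omega]=\int_\omega(\mu^2+|\A u|^2)^{\frac p2}\dif x,\qquad\omega\Subset\Omega.
\end{equation}
A map $u\in\lebe^1_\loc(\Omega;V)$ with $\A u\in\lebe^p_\loc(\Omega;W)$ is a \emph{local minimiser} if $\mathscr F[u;\omega]\leq\mathscr F[u+\varphi;\omega]$ for all open $\omega\Subset\Omega$ and $\varphi\in\hold_c^\infty(\omega;V)$. By convexity, this is equivalent to
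\begin{equation}\label{eq:EL}
\A^*\big((\mu^2+|\A u|^2)^{\frac{p-2}2}\A u\big)=0\qquad\text{in }\mathscr D'(\Omega;V).
\end{equation}
If $p=2$ and $\A$ has constant rank, then $\A u$ is smooth. We therefore assume $p\neq2$.

For strongly quasiconvex integrands, \textsc{Conti \& Gmeineder} \cite{CG} proved that local minimisers are regular outside a closed null set precisely when $\A$ is elliptic. \textsc{Li \& Rai\c t\u a} \cite{LR} obtained partial regularity of $\A u$ for constant rank operators. For quasiconvex integrals of the full gradient, \textsc{De Filippis, Kristensen, Mingione \& Strong} \cite{DKMS} recently showed that the singular set has dimension less than $n$.

More is expected for the model energy \eqref{eq:F}. If $\A=D$, the theorem of \textsc{Uhlenbeck} \cite{U} (see \cite{AF} for $p<2$) gives $\hold^{1,\alpha}$-regularity everywhere. Its proof uses that $|Du|^p$ is a subsolution of a scalar equation, which is a special feature of the gradient and of a few related operators. Otherwise one relies on difference quotients, which lead to
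\begin{equation}\label{eq:classical}
(\mu^2+|\A u|^2)^{\frac{p-2}4}\A u\in\sobo^{1,2}_\loc,
\end{equation}
and on Gehring's lemma, which raises the exponent by a small amount depending on $\A$; cf.\ \cite{FS,DK}. In this way \textsc{Conti, Focardi \& Iurlano} \cite{CFI} treated $\A=\mathbb C^{1/2}\varepsilon$ with an elasticity tensor $\mathbb C$, and showed that for $\mu>0$ the singular set has dimension less than $n-2$. They ask whether full regularity holds for $n\geq3$; see also \cite{BD,CGPS}. The singular minimisers of \textsc{Ne\v cas} \cite{N}, \textsc{\v Sver\'ak \& Yan} \cite{SY} and \textsc{Mooney \& Savin} \cite{MS} belong to convex integrands of a different form.

\subsection{The critical exponent and main results}
With $p'=p/(p-1)$, let
\[
s_p:=1+\min\{p,p'\}\in(2,3).
\]
The first theorem improves \eqref{eq:classical} by an explicit amount that depends neither on $\A$ nor on $n$.

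\begin{theorem}[Regularity]\label{thm:reg}
Let $n\geq3$, $p\in(1,\infty)\setminus\{2\}$ and $\mu\geq0$. Let $\A$ be a constant rank operator of the form \eqref{eq:form}, and let $u$ be a local minimiser of \eqref{eq:F}. Then the following hold:
\begin{enumerate}
\item For every $2<s<s_p$ we have $(\mu^2+|\A u|^2)^{\frac{p-s}{2s}}\A u\in\sobo^{1,s}_\loc(\Omega;W)$.
\item $\A u\in\lebe^r_\loc(\Omega;W)$ for all $r<\frac{np}{n-s_p}$. If $\A$ is elliptic and of first order, and $n<p+s_p$, then $u\in\hold^{0,\alpha}_\loc(\Omega;V)$ for all $0<\alpha<1-\frac{n-s_p}p$.
\item If $\mu>0$, then $\A u$ is locally H\"older continuous outside a relatively closed set $\Sigma\subset\Omega$ with $\dim_{\mathscr H}\Sigma\leq n-s_p$.
\end{enumerate}
\end{theorem}

This covers the $p$-Stokes system and the energies of \cite{CFI}; see Section~\ref{sec:ex}. The second theorem shows that the exponents in (a) and (b) cannot be increased.

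\begin{theorem}[Singular minimisers]\label{thm:sing}
Let $n\geq3$, $p\in(1,\infty)\setminus\{2\}$ and $\mu\geq0$. For every $s\in(s_p,n)$, with at most one exception, there exist
\begin{enumerate}
\item a number $N$ and a first order elliptic operator $\A$ with $V=\R^N$, such that $|\A u|^2=Q(Du)$ for a positive definite quadratic form $Q$ on $\R^{N\times n}$, and
\item a local minimiser $u\in\sobo^{1,p}(\ball(0,1);\R^N)$ of \eqref{eq:F}, smooth away from the origin, with $|Du(x)|\simeq|x|^{\frac{s-n}p}$.
\end{enumerate}
If $n>p+s$, then $u$ is unbounded.
\end{theorem}

In particular, Uhlenbeck's theorem depends on which inner product is placed on the matrices. For a suitable one it fails in three dimensions, however close $p$ is to $2$. Moreover, minimisers are continuous for all first order elliptic operators if $n<p+s_p$, and can be unbounded if $n>p+s_p$.

Both theorems come from one observation. The Fourier transforms of $v=\A u$ and of the stress $\sigma=|v|^{p-2}v$ are orthogonal at each frequency, so formally $\int\langle(-\Delta)^{s/2}v,\sigma\rangle=0$ for every $s$. The choice $s=2$ gives \eqref{eq:classical}. For $s\leq2$ this pairing is positive on all fields, by the inequality of \textsc{Stroock} \cite{St} and \textsc{Varopoulos} \cite{Va}, which rests on the maximum principle. We show that positivity survives beyond that range.

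\begin{theorem}[Contractivity]\label{thm:contr}
Let $n\geq1$, $s>0$ and $p\in(1,\infty)\setminus\{2\}$. Then the following are equivalent:
\begin{enumerate}
\item $\|e^{-t(-\Delta)^{s/2}}f\|_{\lebe^p(\R^n)}\leq\|f\|_{\lebe^p(\R^n)}$ for all $t>0$ and $f\in\lebe^p(\R^n)$.
\item $s\leq s_p$.
\end{enumerate}
\end{theorem}

Failure of contractivity was proved by \textsc{Langer \& Maz'ya} \cite{LM} for differential operators of order greater than two. \textsc{Li \& Sire} \cite{LS} studied related inequalities for higher powers of the Laplacian. The limit $s_p/2\to\frac32$ as $p\to2$ matches the threshold for truncations in fractional Sobolev spaces \cite{BM,MN}.

The proof of Theorem~\ref{thm:reg} counts crossings between two levels, in the tradition of Banach's indicatrix and Doob's upcrossing argument. For Theorem~\ref{thm:sing} we construct the singular fields first, as in \cite{N,SY}. Here the integrand is prescribed, so it is the operator that has to be fitted to them. We do not prove that the dimension bound in Theorem~\ref{thm:reg}(c) is attained. The number $N$ is not explicit, and Theorem~\ref{thm:sing} makes no assertion about a fixed operator such as $\varepsilon$.

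\subsection{Structure of the paper}
Sections~\ref{sec:prelim} and \ref{sec:ops} provide notation and linear tools. Section~\ref{sec:reg} contains the new inequality and the proofs of Theorems~\ref{thm:reg} and \ref{thm:contr}. Theorem~\ref{thm:sing} is proved in Section~\ref{sec:sing}, and examples follow in Section~\ref{sec:ex}. The Appendix supplies the criterion for regular points used in Theorem~\ref{thm:reg}(c).

\section{Preliminary results}\label{sec:prelim}
\subsection{Basic notation}
The symbols $\lesssim$ and $\simeq$ denote one- and two-sided inequalities up to constants, and $\|\cdot\|_r$ is the $\lebe^r$-norm. The Fourier transform is unitary, $\Sp_W$ is the unit sphere of $W$, and $\delta_hf=f(\cdot+h)-f$.

Let $\mathcal C(\Omega)$ be the set of nonnegative $\eta\in\hold_c^\infty(\Omega)$ all of whose positive powers are smooth. If $\zeta\in\hold_c^\infty(\Omega;[0,1])$, then $\exp(1-1/\zeta)$ belongs to $\mathcal C(\Omega)$ and equals $1$ wherever $\zeta=1$.

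For $1<q<\infty$ put $J_q(z)=|z|^{q-2}z$. Then $J_{q'}=J_q^{-1}$, and we have the standard estimates
\begin{equation}\label{eq:mono}
\begin{split}
\langle J_q(y)-J_q(z),y-z\rangle&\simeq(|y|+|z|)^{q-2}|y-z|^2\\
&\simeq(|J_q(y)|+|J_q(z)|)^{q'-2}|J_q(y)-J_q(z)|^2.
\end{split}
\end{equation}
As in the Marcinkiewicz--Zygmund theorem, vectors can be reduced to scalars by averaging. By rotation invariance there is $c_q=c(q,W)>0$ with
\begin{equation}\label{eq:MZ}
|z|^q=c_q\fint_{\Sp_W}|\langle z,a\rangle|^q\dif a,\qquad J_q(z)=c_q\fint_{\Sp_W}J_q(\langle z,a\rangle)\,a\dif a.
\end{equation}
For $w\in\lebe^q(\R^n;W)$ and $h\in\R^n$ we set
\[
G_w(h)=\int\langle\delta_hw,\delta_hJ_q(w)\rangle\dif x,\qquad B_w(h)=\int\langle\delta_h^2w,\delta_h^2J_q(w)\rangle\dif x.
\]
Both functions are bounded, and expanding the differences gives
\begin{equation}\label{eq:BG}
B_w(h)=4G_w(h)-G_w(2h).
\end{equation}
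If $q<2$, then \eqref{eq:mono} and H\"older's inequality yield
\begin{equation}\label{eq:Gcontrols}
\|\delta_hw\|_q^2\lesssim\|w\|_q^{2-q}G_w(h),\qquad\|\delta_hJ_q(w)\|_{q'}^{q'}\lesssim G_w(h).
\end{equation}

\subsection{Harmonic analysis on the sphere}
This subsection is used only in Section~\ref{sec:sing}. Let $\Lambda=(1-\Delta_{\Sp^{n-1}})^{1/2}$, and let $\Hs^t$ be the Sobolev space of real \emph{even} functions on $\Sp^{n-1}$ with norm $\|\Lambda^tf\|_2$. For $t>\frac{n-1}2$ it is an algebra of continuous functions, on which composition with smooth maps acts smoothly. Let $U$ be the isometry of $\Hs^0$ that multiplies spherical harmonics of degree $\ell$ by $(-1)^{\ell/2}$.

\begin{enumerate}[label={\rm(F\arabic*)}]
\item\label{F1} Let $-n<\lambda<0$. The Fourier transform of $|x|^\lambda f(x/|x|)$ is $|\xi|^{-n-\lambda}(T_\lambda f)(\xi/|\xi|)$, where $T_\lambda$ multiplies spherical harmonics of even degree $\ell$ by
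\[
t_\ell(\lambda)=(-1)^{\ell/2}\,2^{\lambda+\frac n2}\,\frac{\Gamma(\frac{\ell+n+\lambda}2)}{\Gamma(\frac{\ell-\lambda}2)}.
\]
This is Bochner's formula \cite[Ch.~IV, \S4]{SW}. Since $|t_\ell(\lambda)|\,\ell^{-\lambda-n/2}\to1$, the map $T_\lambda\colon\Hs^t\to\Hs^{t-\lambda-n/2}$ is an isomorphism.
\item\label{F2} Identify each $\Hs^t$ with $\Hs^0$ by means of $\Lambda^t$. Then, up to compact operators, $T_\lambda$ becomes $U$. Likewise, for $t>\frac{n-1}2$ and $f\in\Hs^t$, multiplication by $f$ on $\Hs^t$ becomes multiplication by $f$ on $\Hs^0$.
\end{enumerate}
The first part of \ref{F2} follows from \ref{F1}. The second holds for smooth $f$ because $[\Lambda^t,f]\Lambda^{-t}$ has order $-1$, and for general $f$ by density.

\section{Vectorial differential operators}\label{sec:ops}
We use the following result, applied to the transposed symbol.

\begin{lemma}[{\textsc{Rai\c t\u a} \cite[Thm.~1]{R}}]\label{lem:raita}
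If $\A$ has constant rank, there is a homogeneous constant coefficient operator $\mathscr A$ with $\ker\mathscr A[\xi]=\operatorname{im}\A[\xi]$ for all $\xi\neq0$.
\end{lemma}

Composing with the Laplacian, we may assume that $\mathscr A$ has positive order.

Let $u$ solve \eqref{eq:EL}. Replace $W$ by $\R\times W$ and $\A$ by $(0,\A)$, let $\mathscr A$ be the corresponding operator from Lemma~\ref{lem:raita}, and put $\mathscr B=(0,\A)^*$. The field $v=(\mu,\A u)\in\lebe^p_\loc$ then satisfies
\begin{equation}\label{eq:system}
\mathscr Av=0,\qquad\mathscr B\sigma=0,\qquad\sigma=J_p(v),
\end{equation}
where $\mathscr A$ and $\mathscr B$ are homogeneous of positive order, have constant rank, and
\begin{equation}\label{eq:orth}
\ker\mathscr A[\xi]=(\ker\mathscr B[\xi])^\perp\qquad\text{for all }\xi\neq0.
\end{equation}
These conditions are invariant under the exchange $(v,p,\mathscr A)\leftrightarrow(\sigma,p',\mathscr B)$.

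Let $\Pi_{\mathscr A}$ be the Fourier multiplier whose symbol is the orthogonal projection onto $(\ker\mathscr A[\xi])^\perp$. It is self-adjoint, and bounded on $\lebe^r$ for $1<r<\infty$ by Mihlin's theorem. By \eqref{eq:orth} we have $\Pi_{\mathscr A}+\Pi_{\mathscr B}=\mathrm{Id}$. Hence, for $f\in\lebe^r$ and $g\in\lebe^{r'}$,
\begin{equation}\label{eq:split}
\int\langle f,g\rangle=\int\langle\Pi_{\mathscr A}f,g\rangle+\int\langle f,\Pi_{\mathscr B}g\rangle.
\end{equation}

\begin{lemma}\label{lem:comm}
Let $\zeta\in\hold_c^\infty(\Omega)$. There are finitely many matrix fields $Z_i\in\hold_c^\infty(\Omega)$ and Fourier multipliers $S_i$ such that
\[
\Pi_{\mathscr A}(\zeta f)=\sum_iS_i(Z_if)\qquad\text{whenever }f\in\lebe^r_\loc(\Omega;W),\ 1<r<\infty,\ \mathscr Af=0.
\]
The $S_i$ and their adjoints map $\lebe^r$ boundedly into $\sobo^{1,r}$ for all $1<r<\infty$. In particular,
\begin{equation}\label{eq:gain}
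\|\delta_h^2\Pi_{\mathscr A}(\zeta f)\|_r\lesssim|h|\sum_i\|\delta_h(Z_if)\|_r.
\end{equation}
\end{lemma}
\begin{proof}
Let $k$ be the order of $\mathscr A$. The Leibniz rule gives $\mathscr A(\zeta f)=\sum_{|\beta|<k}\partial^\beta(Z_\beta f)$ with $Z_\beta\in\hold_c^\infty(\Omega)$. The symbol of $\Pi_{\mathscr A}$ is $\mathscr A[\xi]^\dagger\mathscr A[\xi]$. Since the rank is constant, the pseudoinverse $\mathscr A[\xi]^\dagger$ is smooth for $\xi\neq0$, and it is homogeneous of degree $-k$. Choose an even $\vartheta\in\hold_c^\infty(\R^n)$ equal to $1$ near the origin. Then
\[
\Pi_{\mathscr A}(\zeta f)=\vartheta(D)\Pi_{\mathscr A}(\zeta f)+\sum_{|\beta|<k}S_\beta(Z_\beta f),
\]
where $S_\beta$ has the symbol $\mathrm i^{|\beta|-k}(1-\vartheta(\xi))\xi^\beta\mathscr A[\xi]^\dagger$. All symbols on the right, and their products with $\xi_j$, satisfy Mihlin's condition. Finally, \eqref{eq:gain} follows from $\|\delta_h^2g\|_r\leq|h|\,\|\delta_hDg\|_r$.
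\end{proof}

\section{Level crossings and the proof of Theorem~\ref{thm:reg}}\label{sec:reg}
\subsection{A family of Stroock--Varopoulos-type inequalities}
We begin with a nonlinear version of the bound $\|\delta_hw\|_2\leq h\|w'\|_2$. Put
\[
\varrho(\tau)=\int_\tau^1\Big(\frac1\ell-1\Big)\dif\ell\quad(0<\tau<1),\qquad\text{so that}\quad\int_0^1\varrho(\tau)\dif\tau=\frac12.
\]

\begin{lemma}\label{lem:cross}
Let $w,\Phi\colon\R\to\R$ be locally absolutely continuous, with $\Phi$ nondecreasing, and let $h>0$. Then
\[
\int_\R\delta_hw\;\delta_h\Phi(w)\dif x\leq h^2\int_{\{w'\neq0\}}|w'|^2\int_0^1\sum_\pm\Phi'(w\pm\tau h|w'|)\,\varrho(\tau)\dif\tau\dif x.
\]
\end{lemma}
\begin{proof}
For $a<b$, let $E_{a,b}$ be the set of $x$ such that both $a$ and $b$ lie strictly between $w(x)$ and $w(x+h)$. Call a bounded component $I$ of $\{a<w<b\}$ a \emph{crossing} if $w$ equals $a$ at one endpoint and $b$ at the other.

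If $x\in E_{a,b}$, then $[x,x+h]$ contains a crossing. A given crossing $I$ lies in $[x,x+h]$ for a set of $x$ of measure $(h-|I|)_+$. Since $\int_I|w'|\geq b-a$, we have $h-|I|\leq\int_I\big(\frac{h|w'|}{b-a}-1\big)$. Summing over the crossings, which are disjoint, gives
\begin{equation}\label{eq:cross}
|E_{a,b}|\leq\int_{\{a<w<b\}}\Big(\frac{h|w'|}{b-a}-1\Big)_+\dif x.
\end{equation}
For $y<z$ we have $(z-y)(\Phi(z)-\Phi(y))=\iint_{y<a<b<z}(\Phi'(a)+\Phi'(b))\dif a\dif b$. By Tonelli's theorem and \eqref{eq:cross},
\[
\int_\R\delta_hw\;\delta_h\Phi(w)\dif x\leq\int_\R\iint_{a<w(x)<b}(\Phi'(a)+\Phi'(b))\Big(\frac{h|w'(x)|}{b-a}-1\Big)_+\dif a\dif b\dif x.
\]
Fix $x$ with $r=h|w'(x)|>0$. In the term containing $\Phi'(b)$, substitute $b=w(x)+r\tau$ and $a=b-r\ell$, where $0<\tau<\ell$. This gives $r^2\int_0^1\Phi'(w+r\tau)\varrho(\tau)\dif\tau$. The term containing $\Phi'(a)$ is symmetric.
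\end{proof}

The next proposition assumes only one weak derivative, so it applies to minimisers without any approximation.

\begin{proposition}[of Stroock--Varopoulos type]\label{prop:SV}
Let $1<q<2<s<q+1$, let $e\in\Sp^{n-1}$ and let $w\in\sobo^{1,q}(\R^n;W)$. If $\int_0^\infty|B_w(he)|h^{-1-s}\dif h<\infty$, then
\[
\int_{\{w\neq0\}}|w|^{q-s}|\partial_ew|^s\dif x\leq C(q,s,W)\int_0^\infty B_w(he)\frac{\dif h}{h^{1+s}}.
\]
\end{proposition}
\begin{proof}
\emph{Step 1. A one-dimensional integral.} For $r>0$ and $t\geq0$ put
\[
k(r)=2-(1+r)^{q-2}-|1-r|^{q-2},\qquad\Theta(t)=\int_t^\infty k(r)r^{1-s}\dif r.
\]
The integral converges absolutely, since $k(r)=O(r^2)$ near $0$. We claim that $\Theta>0$ on $[0,\infty)$. Substituting $y\mapsto1/y$ on $\{|y|>1\}$ gives
\[
\Theta(0)=\mathrm{p.v.}\!\int_\R\frac{1-|y|^{q-2}}{|1-y|^{s-1}}\dif y=\int_{-1}^1\frac{(1-|y|^{2-q})(|y|^{s-3}-|y|^{q-2})}{|1-y|^{s-1}}\dif y.
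\]
This is positive because $s-3<q-2$.

By convexity, $k<0$ on $(0,1)$. On $(1,\infty)$ the function $k$ increases from $-\infty$ to $2$. So $\Theta$ first increases and then decreases to $0$, and the claim follows.

\emph{Step 2. An upper bound.} Write $w_a=\langle w,a\rangle$ for $a\in\Sp_W$, and let $H(h)=h^{-2}G_w(he)$. On the set of $(a,x)\in\Sp_W\times\R^n$ where $w_a\neq0$ and $\partial_ew_a\neq0$, define
\[
\dif\nu=c_q(q-1)|w_a|^{q-2}|\partial_ew_a|^2\dif x\dif a,\qquad\beta=\frac{|\partial_ew_a|}{|w_a|},
\]
where $\mathrm da$ is normalised. Let $H_0$ be the total mass of $\nu$. By \eqref{eq:MZ}, $G_w=c_q\fint G_{w_a}\dif a$. Since $w$ is absolutely continuous on almost every line parallel to $e$, Fatou's lemma gives $H_0\leq\liminf_{h\to0}H(h)$.

By \eqref{eq:BG} we have $H(h)-H(2h)=B_w(he)/(4h^2)$. Telescoping yields, for almost every $h>0$,
\begin{equation}\label{eq:upper}
H_0-H(h)\leq R(h):=\sum_{j\geq1}\frac{B_w(2^{-j}he)}{4(2^{-j}h)^2}.
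\end{equation}
Here the series converges absolutely in $\lebe^1(h^{1-s}\mathrm dh)$ by assumption, and
\begin{equation}\label{eq:Rint}
\int_0^\infty R(h)h^{1-s}\dif h=\frac1{4(2^{s-2}-1)}\int_0^\infty B_w(he)\frac{\dif h}{h^{1+s}}.
\end{equation}
In particular, $H_0<\infty$.

\emph{Step 3. A lower bound.} Apply Lemma~\ref{lem:cross} with $\Phi=J_q$ to $w_a$ on the lines parallel to $e$. Integrating over these lines and over $a$, we obtain
\[
H_0-H(h)\geq\iint_0^1k(\tau h\beta)\varrho(\tau)\dif\tau\dif\nu.
\]
Since $k\leq2$ and $\nu$ is finite, we may integrate against $h^{1-s}$ over $(\epsilon,\infty)$ and change the order of integration. With \eqref{eq:upper}, this gives
\[
\int_\epsilon^\infty R(h)h^{1-s}\dif h\geq\iint_0^1(\tau\beta)^{s-2}\,\Theta(\epsilon\tau\beta)\,\varrho(\tau)\dif\tau\dif\nu.
\]
The integrand on the right is nonnegative by Step~1. Letting $\epsilon\to0$ and using Fatou's lemma, we see that \eqref{eq:Rint} is bounded below by a positive multiple of
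\[
\int\beta^{s-2}\dif\nu=c_q(q-1)\fint_{\Sp_W}\int_{\{w_a\neq0\}}|w_a|^{q-s}|\partial_ew_a|^s\dif x\dif a.
\]
Finally, $|w_a|^{q-s}\geq|w|^{q-s}$, and $c_s\fint|\partial_ew_a|^s\dif a=|\partial_ew|^s$.
\end{proof}

The restriction on $s$ is necessary. The examples showing this are also the building blocks for Theorem~\ref{thm:sing}.

\begin{lemma}\label{lem:neg}
Let $1<q<2$, $s>q+1$ and $d\geq1$. There is $\phi=\eta\phi_0$, with $\eta\in\mathcal C(\ball(0,1))$ and $\phi_0\in\hold^\infty(\R^d;\R^2\setminus\{0\})$, such that
\[
I(\phi):=\int_{\R^d}\langle(-\Delta)^{s/2}\phi,J_q(\phi)\rangle\dif y<0.
\]
\end{lemma}
\begin{proof}
Let first $d=1$. Take $\eta\in\mathcal C(\R)$ equal to $1$ near $0$, take $\zeta\in\hold_c^\infty(\R)$, and let $|t|$ be small. For large $R$,
\[
\phi_R(y):=\eta(y/R)\,(1+t\zeta(y),y)=\eta(y/R)\,(1,y)+(t\zeta(y),0).
\]
Applied to the first summand, $(-\Delta)^{s/2}$ gives a function of size $O(R^{1-s})$, whereas $\|J_q(\phi_R)\|_1=O(R^q)$. So this summand contributes $O(R^{q+1-s})\to0$. Since $(-\Delta)^{s/2}\zeta\in\lebe^1$ and the first component of $J_q(\phi_R)$ is bounded,
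\[
\lim_{R\to\infty}I(\phi_R)=t\int_\R(1+y^2)^{\frac{q-2}2}(-\Delta)^{s/2}\zeta\dif y+O(t^2).
\]
The function $(1+y^2)^{(q-2)/2}$ is not a polynomial, so its Fourier transform is not supported at the origin. Hence the last integral is nonzero for some Schwartz function $\zeta$, and by density for some $\zeta\in\hold_c^\infty$. Choosing $t$ and then $R$, we obtain $I(\phi_R)<0$.

For $d>1$, fix this $\phi_R$ and a nonzero $\tilde\eta\in\mathcal C(\R^{d-1})$. By Plancherel's theorem, $L^{1-d}I(\phi_R(y_1)\tilde\eta(y''/L))\to I(\phi_R)\int\tilde\eta^q$ as $L\to\infty$, where $y=(y_1,y'')$. A final dilation places the support in the unit ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contr}]
By duality we may assume $p<2$. The semigroup is given by convolution with real integrable kernels. By \eqref{eq:MZ}, contractivity for real-valued functions is equivalent to contractivity for $\R^2$-valued ones.

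Ad `(a)$\Rightarrow$(b)'. If $s>p+1$ and $\phi$ is as in Lemma~\ref{lem:neg}, then $\|e^{-t(-\Delta)^{s/2}}\phi\|_p^p$ has the derivative $-pI(\phi)>0$ at $t=0$.

Ad `(b)$\Rightarrow$(a)'. For $s\leq2$ the kernels are probability densities. Let $2<s<p+1$ and $w\in\sobo^{4,p}$. Comparing symbols, we find
\[
(-\Delta)^{s/2}w=c\int_{\Sp^{n-1}}\int_0^\infty\delta_{-he}^2\delta_{he}^2w\,\frac{\dif h}{h^{1+s}}\dif e
\]
with $c>0$, and the integral converges absolutely in $\lebe^p$. Proposition~\ref{prop:SV} gives $I(w)\geq0$. Thus $\|e^{-t(-\Delta)^{s/2}}f\|_p$ is nonincreasing in $t$ for $f\in\hold_c^\infty$. The case $s=p+1$ follows by Fatou's lemma, and general $f$ by density.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg}}
We work with the system \eqref{eq:system}. The field
\[
f:=|v|^{\frac ps-1}v=|\sigma|^{\frac{p'}s-1}\sigma
\]
is unchanged when $v$ and $\sigma$ are exchanged. It therefore suffices to treat $1<p<2$, for which $s_p=p+1$.

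\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Ad (a). For $\eta\in\mathcal C(\Omega)$ put $w=\eta v$, so that $J_p(w)=\eta^{p-1}\sigma$. Suppose that, for some $\theta\in[0,2]$ and every such $\eta$,
\begin{equation}\label{eq:Htheta}
G_w(h)\lesssim|h|^\theta\qquad\text{for }|h|\leq1.
\end{equation}
This is true for $\theta=0$. By \eqref{eq:Gcontrols}, every $Z\in\hold_c^\infty(\Omega)$ then satisfies
\[
\|\delta_h(Zv)\|_p\lesssim|h|^{\theta/2},\qquad\|\delta_h(Z\sigma)\|_{p'}\lesssim|h|^{\theta/p'}.
\]
We use \eqref{eq:split}, and apply \eqref{eq:gain} to both $\mathscr A$ and $\mathscr B$. This gives
\begin{equation}\label{eq:Bbound}
\begin{split}
|B_w(h)|&\leq\|\delta_h^2\Pi_{\mathscr A}(\eta v)\|_p\|\delta_h^2(\eta^{p-1}\sigma)\|_{p'}+\|\delta_h^2(\eta v)\|_p\|\delta_h^2\Pi_{\mathscr B}(\eta^{p-1}\sigma)\|_{p'}\\
&\lesssim|h|^{1+\frac\theta2+\frac\theta{p'}}.
\end{split}
\end{equation}
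Now iterate $G_w(h)=\frac14G_w(2h)+\frac14B_w(h)$ until the increment has length at least $1$. It follows that \eqref{eq:Htheta} holds with any exponent $\theta'\leq2$ such that $\theta'<1+\frac\theta2+\frac\theta{p'}$.

For $0\leq\theta\leq2$ we have $1+\frac\theta2+\frac\theta{p'}\geq\theta+\frac2{p'}$. So after finitely many steps \eqref{eq:Htheta} holds with $\theta=2$. Then $w\in\sobo^{1,p}$ by \eqref{eq:Gcontrols}, and \eqref{eq:Bbound} becomes
\[
|B_w(h)|\lesssim|h|^{2+\frac2{p'}}.
\]
Since $p<2$, we have $2+\frac2{p'}>p+1>s$. Proposition~\ref{prop:SV} therefore applies in each coordinate direction, and
\[
\int_{\{w\neq0\}}|w|^{p-s}|Dw|^s\dif x<\infty.
\]
As $Dw=0$ almost everywhere on $\{w=0\}$, the maps $(\epsilon+|w|)^{p/s-1}w$ are bounded in $\sobo^{1,s}$. Letting $\epsilon\to0$ shows that $f\in\sobo^{1,s}_\loc$. The field in (a) consists of components of $f$.

Ad (b). Sobolev's embedding gives $|f|^s\in\lebe^{n/(n-s)}_\loc$, and $|\A u|^p\leq|f|^s$. Now let $s\nearrow s_p$. If $\A$ is elliptic and of first order, then $\A u\in\lebe^r_\loc$ implies $u\in\sobo^{1,r}_\loc$, and Morrey's embedding applies.

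Ad (c). A map in $\sobo^{1,s}_\loc$ has $\lebe^s$-Lebesgue points outside a set of Hausdorff dimension at most $n-s$ \cite[\S\S4.7--4.8]{EG}. At such a point $x_0$ of $f$, we have $\fint_{\ball(x_0,r)}|v-z_0|^p\to0$ for some $z_0$. If $\mu>0$, both $|v|$ and $|\sigma|$ are bounded away from zero, so $z_0\neq0$. By Lemma~\ref{lem:eps}, $v$ and $\sigma$ are H\"older continuous near $x_0$. The set $\Sigma$ of points without such a neighbourhood is relatively closed and does not depend on $s$. Letting $s\nearrow s_p$ completes the proof.
\end{proof}

\section{Homogeneous fields and the proof of Theorem~\ref{thm:sing}}\label{sec:sing}
Fix $n\geq3$ and $s\in(s_p,n)$ with $s\neq n(1-\frac12\min\{p,p'\})$. Put
\[
\lambda=\frac{s-n}p,\qquad\gamma=\frac{s-n}{p'}=(p-1)\lambda.
\]
Then $\lambda,\gamma\in(-n,0)$ and $\lambda+\gamma=s-n$. We use the spaces
\[
X=\Hs^{2n},\qquad X_\lambda=T_\lambda X=\Hs^{\frac{3n}2-\lambda},\qquad X_\gamma=T_\gamma X=\Hs^{\frac{3n}2-\gamma},
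\]
and keep the same letters for their vector-valued versions.

If $\A u=|x|^\lambda v(x/|x|)$ is to solve \eqref{eq:EL} with $\mu=0$, then $T_\lambda v$ and $T_\gamma J_p(v)$ must be orthogonal at every point of the sphere. We first make their inner product negative everywhere, then make it vanish, and finally construct $\A$.

In Sections~\ref{sec:negative} and \ref{sec:exact} we assume $p<2$. Then $\lambda<\gamma$, so $X_\lambda$ embeds compactly into $X_\gamma$. Moreover $\lambda\neq-\frac n2$, by the choice of $s$.

\subsection{A field with negative pairing}\label{sec:negative}
Write $x=(x',x_n)$. For smooth $\phi,\psi$ supported in the unit ball of $\R^{n-1}$, and $0<\epsilon\leq1$, define
\[
\phi^{\lambda,\epsilon}(x)=|x_n|^\lambda\phi\Big(\frac{x'}{\epsilon x_n}\Big),\qquad g_\epsilon[\phi,\psi]=\epsilon^{s+1-n}\langle T_\lambda\phi^{\lambda,\epsilon},T_\gamma\psi^{\gamma,\epsilon}\rangle.
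\]
The restriction of $\phi^{\lambda,\epsilon}$ to the sphere is smooth, even, and supported within distance $\epsilon$ of $\pm e_n$.

\begin{lemma}\label{lem:bump}
We have $|g_\epsilon(\xi)|\leq C\epsilon^{-1}(1+|\xi_n|/\epsilon)^{-n}$ and $|\nabla g_\epsilon|\leq C\epsilon^{-2}$, where $C\lesssim\|\phi\|_{\hold^j}\|\psi\|_{\hold^j}$ for some fixed $j$. As $\epsilon\to0$, the measures $g_\epsilon\mathscr H^{n-1}$ converge weakly to the image $\nu[\phi,\psi]$ of
\[
2|\zeta|^s\operatorname{Re}\big(\widehat\phi(\zeta)\cdot\overline{\widehat\psi(\zeta)}\big)\dif\zeta\qquad\text{under}\quad\R^{n-1}\ni\zeta\mapsto(\zeta/|\zeta|,0).
\]
\end{lemma}
\begin{proof}
Let $g$ be the inner product of the Fourier transforms of $\phi^{\lambda,1}$ and $\psi^{\gamma,1}$. By \ref{F1}, it is smooth away from $0$ and homogeneous of degree $-n-s$. Scaling in $x'$ gives $g_\epsilon(\xi)=\epsilon^{-1}g(\xi',\xi_n/\epsilon)$. This implies the bounds. It also shows that the limit is the measure on the equator with density $\int_\R g(\omega,\tau)\dif\tau$, where $\omega\in\Sp^{n-2}$. Now
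\[
\widehat{\phi^{\lambda,1}}(\omega,\tau)=\frac1{\sqrt{2\pi}}\int_\R|t|^{\lambda+n-1}\widehat\phi(t\omega)e^{-\mathrm it\tau}\dif t.
\]
By Parseval's formula, the density equals $\int_\R|t|^{s+n-2}\widehat\phi(t\omega)\cdot\overline{\widehat\psi(t\omega)}\dif t$. Polar coordinates in $\R^{n-1}$ give the claim.
\end{proof}

Thus a small cap in physical space influences a whole band of frequencies. For $n\geq3$, disjoint caps can be arranged so that every frequency lies in many bands.

\begin{lemma}\label{lem:negative}
There is a smooth even map $v^0\colon\Sp^{n-1}\to\R^l\setminus\{0\}$, for some $l$, such that $\langle T_\lambda v^0,T_\gamma J_p(v^0)\rangle<0$ everywhere.
\end{lemma}
\begin{proof}
Take $\phi$ from Lemma~\ref{lem:neg} with $q=p$ and $d=n-1$, and let $\psi=J_p(\phi)$. Then $\psi$ is smooth, $J_p(\phi^{\lambda,\epsilon})=\psi^{\gamma,\epsilon}$, and $g_\epsilon=g_\epsilon[\phi,\psi]$ satisfies $\int g_\epsilon\to2I(\phi)<0$.

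We place copies of $\phi^{\lambda,\epsilon}$ by Mat\'ern's hard-core construction. Take a Poisson process on $\mathrm O(n)$ whose intensity is $\epsilon^{1-n}$ times normalised Haar measure. Call $\pm Re_n\in\Sp^{n-1}/\{\pm1\}$ the centre of $R$. Let $\mathcal R$ consist of those points of the process whose centre is at distance greater than $2\epsilon$ from all other centres. Each point is retained with the same probability, which is bounded below independently of $\epsilon$. Hence, for small $\epsilon$ and all $\xi$,
\[
S(\xi):=\sum_{R\in\mathcal R}\epsilon\,g_\epsilon(R^\top\xi)\qquad\text{satisfies}\qquad\mathbb E\,S(\xi)\leq-2c\,\epsilon^{2-n}
\]
with a fixed $c>0$.

Partition $\Sp^{n-1}/\{\pm1\}$ into the Voronoi cells of a maximal $\epsilon$-separated set $\{y_j\}$. Each cell contains at most one retained centre. Its contribution to $S(\xi)$ is bounded by $b_j=C(1+|\langle\xi,y_j\rangle|/\epsilon)^{-n}$, and depends only on the points with centres within distance $3\epsilon$ of $y_j$. The cells can therefore be split into a bounded number of classes, each with independent contributions.

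We have $\sum b_j^2\lesssim\epsilon^{2-n}$. Hoeffding's inequality \cite{H} bounds the probability that a sum of independent variables $|Y_j|\leq b_j$ exceeds its mean by $t$ by $\exp(-t^2/(2\sum b_j^2))$. Applied to each class, it gives
\[
\mathbb P\big(S(\xi)>-c\,\epsilon^{2-n}\big)\leq C\exp(-c'\epsilon^{2-n}).
\]
Since $n\geq3$, for small $\epsilon$ there is an outcome with $S\leq-c\,\epsilon^{2-n}$ at all $O(\epsilon^{3-3n})$ points of an $\epsilon^3$-net. As $|\nabla S|\lesssim\epsilon^{-n}$, this outcome has $S<0$ everywhere.

Fix it, and put $v=(\phi^{\lambda,\epsilon}\circ R^\top)_{R\in\mathcal R}$, with values in $(\R^2)^{\mathcal R}$. The components have disjoint supports on the sphere. So $J_p(v)=(\psi^{\gamma,\epsilon}\circ R^\top)_{R\in\mathcal R}$, and $\langle T_\lambda v,T_\gamma J_p(v)\rangle$ is a positive multiple of $S$.

It remains to remove the zeros of $v$. Since all roots of the cut-off in $\phi$ are smooth, $|D^jv|\leq C_{j,\theta}|v|^{1-\theta}$ for all $j$ and $0<\theta<1$. By the chain rule, $J_p(\delta,v)$ is bounded in every $\hold^j$ as $\delta\to0$. It therefore converges to $(0,J_p(v))$ in $\hold^\infty$. Take $v^0=(\delta,v)$ with $\delta>0$ small.
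\end{proof}

\subsection{Exact orthogonality}\label{sec:exact}
We now freeze the modulus of $v^0$. Put $\rho=|v^0|^2$ and $\kappa=|v^0|^{p-2}$. For $f\in X$ with any finite number of components, let
\[
\mathcal Q(f)=\big(|f|^2,\langle T_\lambda f,T_\gamma(\kappa f)\rangle\big)\in X\times X_\gamma.
\]
Concatenating components adds the values of $\mathcal Q$. So the set $\mathcal K$ of all these values is a convex cone.

\begin{lemma}\label{lem:dual}
If a nonzero continuous linear functional $\mathcal L$ on $X\times X_\gamma$ is nonnegative on $\mathcal K$, then $\mathcal L(\rho,0)>0$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:upward}
(0,g)\in\overline{\mathcal K}\qquad\text{for every smooth even }g\geq0.
\end{equation}
We use that averaging over rotations smooths. Let $\nu_R$, $R\in\mathrm O(n)$, be measures on the sphere. For $R_0\in\mathrm O(n)$, invariance of Haar measure gives $(R_0)_\#\int R_\#\nu_R\dif R=\int R_\#\nu_{R_0^{-1}R}\dif R$. So bounds in total variation for all $R$-derivatives of $\nu_R$ give bounds for $\int R_\#\nu_R\dif R$ in every $\hold^j$. Under such bounds, weak convergence of these averages implies convergence in $\hold^\infty$.

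Let $\phi$ be a real test function supported in the unit ball of $\R^{n-1}$, and consider
\begin{equation}\label{eq:avg}
\epsilon^{s+1-n}\int_{\mathrm O(n)}\frac{g(Re_1)}{\kappa(Re_n)}\,\mathcal Q(\phi^{\lambda,\epsilon}\circ R^\top)\dif R\ \in\overline{\mathcal K}.
\end{equation}
Since $\epsilon^{s+1-n}\int_{\Sp^{n-1}}|\phi^{\lambda,\epsilon}|^2=O(\epsilon^s)$, the first component tends to $0$ in $\hold^\infty$.

For the second component, note that $(\kappa\circ R)\phi^{\lambda,\epsilon}=(\psi_{\epsilon,R})^{\gamma,\epsilon}$ on the sphere, where
\[
\psi_{\epsilon,R}(y)=\kappa(R\theta)\,\theta_n^{\lambda-\gamma}\phi(y),\qquad\theta=\frac{(\epsilon y,1)}{|(\epsilon y,1)|}.
\]
As $\epsilon\to0$, this converges to $\kappa(Re_n)\phi(y)$, smoothly in $(y,R)$. By Lemma~\ref{lem:bump}, \eqref{eq:avg} converges in $\hold^\infty$ to $\big(0,\int g(Re_1)R_\#\nu[\phi,\phi]\dif R\big)$.

Now take $\phi(y)=\eta(y)\cos(Ly_1)$ with a fixed cut-off $\eta\neq0$. As $L\to\infty$, the normalised positive measures $\nu[\phi,\phi]$ converge weakly to the uniform measure on $\{\pm e_1\}$. The corresponding averages converge to a fixed positive multiple of $g$. This proves \eqref{eq:upward}.

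By Lemma~\ref{lem:negative}, $\mathcal Q(v^0)=(\rho,g^0)$ with $g^0$ smooth and negative. Hence \eqref{eq:upward} gives $(\rho,tg)\in\overline{\mathcal K}$ for every smooth even $g$ and all small $|t|$. If $\mathcal L(\rho,0)\leq0$, it follows that $\mathcal L(\rho,0)=0$ and that $\mathcal L$ vanishes on $\{0\}\times X_\gamma$. Applying $\mathcal L$ to $\mathcal Q(\sqrt{\rho+tg})$ then shows $\mathcal L(g,0)=0$. So $\mathcal L=0$.
\end{proof}

\begin{proposition}\label{prop:exact}
There is a nowhere vanishing $v\in X$, whose first component is a nonzero constant, such that the map
\[
f\mapsto\langle T_\lambda f,T_\gamma J_p(f)\rangle\in X_\gamma
\]
vanishes at $v$ and has surjective derivative there.
\end{proposition}
\begin{proof}
Let $H(\xi)=\sqrt{n/(n-1)}\,(\xi\otimes\xi-\frac1n\mathrm{Id})$. Its entries are spherical harmonics of degree two, and $|H|=1$. Put $a=(1,H)$ and $t_\ell=t_\ell(\lambda)$, so that $T_\lambda a=(t_0,t_2H)$. We have
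\[
D\mathcal Q(a)\varphi=\big(2\langle a,\varphi\rangle,\ \langle T_\lambda a,T_\gamma(\kappa\varphi)\rangle+\langle T_\lambda\varphi,T_\gamma(\kappa a)\rangle\big).
\]
The last term is compact from $X$ to $X_\gamma$. By \ref{F2}, $D\mathcal Q(a)$ is a compact perturbation of an operator on $\Hs^0$ whose adjoint is
\[
(f,g)\mapsto(\alpha_1,\alpha_2)=\big(2f+t_0\kappa\,Ug,\ 2Hf+t_2\kappa\,U(Hg)\big).
\]
This adjoint is bounded below. Indeed,
\[
\|\kappa^{-1}(\alpha_2-H\alpha_1)\|_2=\|t_2U(Hg)-t_0H\,Ug\|_2\geq\big||t_2|-|t_0|\big|\,\|g\|_2,
\]
and $|t_2/t_0|=(n+\lambda)/|\lambda|\neq1$. So $D\mathcal Q(a)$ has closed range of finite codimension.

Suppose $\mathcal L\neq0$ annihilates this range. Lemma~\ref{lem:dual}, applied to $\pm\mathcal L$, shows that $\mathcal L(\mathcal Q(b))\neq0$ for some $b$. Since $D\mathcal Q(b)b=2\mathcal Q(b)$, appending $b$ to $a$ lowers the codimension. After finitely many steps $D\mathcal Q(a)$ is onto. In particular, $\mathcal K$ has nonempty interior.

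By the Hahn--Banach theorem and Lemma~\ref{lem:dual}, $(\rho,0)$ is an interior point of $\mathcal K$. For small $t>0$ we can therefore write $(\rho,0)-\mathcal Q(ta)=\mathcal Q(b)$. Put $v=(ta,b)$. Then $|v|^2=\rho$, so $J_p(v)=\kappa v$ and $\langle T_\lambda v,T_\gamma J_p(v)\rangle=0$.

Given $g\in X_\gamma$, choose $\varphi$ with $D\mathcal Q(v)\varphi=(0,g)$. Then $\langle v,\varphi\rangle=0$, so $DJ_p(v)\varphi=\kappa\varphi$. Hence the derivative in the statement maps $\varphi$ to $g$.
\end{proof}

\subsection{Construction of the operator}
From now on $p\neq2$ is arbitrary. Let $W=W_1\oplus W_2$ be an orthogonal sum. For nowhere vanishing $v=(v_1,v_2)\in X$, write $J_p(v)=(\sigma_1,\sigma_2)$. For an even map $M\colon\Sp^{n-1}\to\mathscr L(W_1;W_2)$, put
\[
\mathcal G(v,M)=\big(T_\lambda v_2-MT_\lambda v_1,\ T_\gamma\sigma_1+M^\top T_\gamma\sigma_2\big)\in X_\lambda\times X_\gamma.
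\]
Thus $\mathcal G(v,M)=0$ means that $T_\lambda v(\xi)$ lies in the graph of $M(\xi)$, and that $T_\gamma J_p(v)(\xi)$ is orthogonal to this graph.

\begin{lemma}\label{lem:poly}
There exist $W_1,W_2$, a nowhere vanishing $v\in X$, an even polynomial map $M$, and a finite dimensional space $\mathcal P$ of such maps, such that
\begin{equation}\label{eq:star}
\mathcal G(v,M)=0\qquad\text{and}\qquad D\mathcal G(v,M)\colon X\times\mathcal P\to X_\lambda\times X_\gamma\ \text{ is onto}.
\end{equation}
This property persists if orthogonal summands are added to $W_1$ and $W_2$, with $v$, $M$ and $\mathcal P$ extended by zero.
\end{lemma}
\begin{proof}
Exchange $v\leftrightarrow J_p(v)$, $p\leftrightarrow p'$, $W_1\leftrightarrow W_2$ and $M\leftrightarrow-M^\top$. This only swaps the two components of $\mathcal G$, and $J_p$ is a diffeomorphism on the nowhere vanishing elements of $X$. So we may assume $p<2$. Then $\mathcal G$ is a smooth function of $v\in X$ and $M\in X_\lambda$.

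Take $v$ from Proposition~\ref{prop:exact}, and let $W_1=\R$ correspond to its first component. Then $T_\lambda v_1$ is a nonzero constant, and we set $M=T_\lambda v_2/T_\lambda v_1\in X_\lambda$. The components of $\mathcal G$ satisfy, identically in $(v,M)$,
\begin{equation}\label{eq:Gid}
\langle T_\lambda v,T_\gamma J_p(v)\rangle=\langle\mathcal G_1,T_\gamma\sigma_2\rangle+(T_\lambda v_1)\,\mathcal G_2.
\end{equation}
So $\mathcal G(v,M)=0$.

The full derivative of $\mathcal G$ is onto. Indeed, given $(g_1,g_2)$, choose the variation of $v$ so that the left-hand side of \eqref{eq:Gid} has derivative $\langle g_1,T_\gamma\sigma_2\rangle+(T_\lambda v_1)g_2$. Then choose the variation of $M$ so that $\mathcal G_1$ has derivative $g_1$. By \eqref{eq:Gid}, $\mathcal G_2$ has derivative $g_2$.

Next, the partial derivative $D_v\mathcal G$ is Fredholm. By \ref{F2}, in the variable $\psi=U\varphi\in\Hs^0$ it is a compact perturbation of
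\[
\psi\mapsto\big(\psi_2-M\psi_1,\ (A\psi)_1+M^\top(A\psi)_2\big),\qquad A=U\,DJ_p(v)\,U^{-1}.
\]
The operator $A$ is bounded and coercive. So this map is invertible, by the Lax--Milgram lemma on the closed subspace $\{\psi_2=M\psi_1\}$.

Even polynomials are dense in $X_\lambda$. Hence there is a finite dimensional space $\mathcal P$ of them such that $D\mathcal G$ is already onto from $X\times\mathcal P$. Let $M'$ be an even polynomial close to $M$. The implicit function theorem gives a zero of $\mathcal G$ in $X\times(M'+\mathcal P)$ close to $(v,M)$, at which the derivative is still onto. This proves \eqref{eq:star}.

On added summands, the derivative with respect to $v$ is block diagonal. Its blocks are $T_\lambda$ and $T_\gamma(|v|^{p-2}\,\cdot\,)$, and both are isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}, case $\mu=0$]
Take the data of Lemma~\ref{lem:poly}. After enlarging $W_1$, there are symmetric Clifford matrices $E_1,\dots,E_n$ on $W_1$. Thus $\mathbb D=\sum E_j\partial_j$ satisfies $\mathbb D[\xi]^2=|\xi|^2\mathrm{Id}$. Choose an even $k\geq2$ such that each $\widetilde M\in M+\mathcal P$ has the form $\sum_{|\alpha|=k}\widetilde M_\alpha\xi^\alpha$ on the sphere.

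We use unknowns $u=(u_\alpha)_{|\alpha|\leq k}$, where each $u_\alpha$ takes values in $W_1$. For every $\alpha\neq0$, choose an index $j=j(\alpha)$ with $\alpha_j>0$ and put
\[
(\mathbb Ku)_\alpha=\mathbb Du_\alpha-\partial_ju_{\alpha-e_j}.
\]
For $t\neq0$ and $\widetilde M\in M+\mathcal P$, define the first order operator
\[
\A u=\Big(\mathbb Du_0,\ t^{-1}\mathbb Ku\ ;\ \sum_{|\alpha|=k}\widetilde M_\alpha\mathbb Du_\alpha,\ t\,Du\Big).
\]
Its values lie in an enlarged space $(W_1\oplus W_1')\oplus(W_2\oplus W_2')$. Since $|\A u|\geq|t||Du|$, it has property (a) of the theorem.

Let $|\xi|=1$. The map $b\mapsto(\mathbb D[\xi]b_0,\mathbb K[\xi]b)$ is block triangular with diagonal blocks $\mathbb D[\xi]$, so it is invertible. If $\mathbb K[\xi]b=0$, then $b_\alpha=\xi^\alpha\mathbb D[\xi]^{|\alpha|}b_0$, and hence
\[
\sum_{|\alpha|=k}\widetilde M_\alpha\mathbb D[\xi]b_\alpha=\widetilde M(\xi)\,\mathbb D[\xi]b_0.
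\]
Solving $(\mathbb D[\xi]b_0,\mathbb K[\xi]b)=(z,tz')$ for $b$, we see that $\operatorname{im}\A[\xi]$ is the graph of a linear map $\widetilde M_t(\xi)\colon W_1\oplus W_1'\to W_2\oplus W_2'$. This map is even in $\xi$ and smooth in $(\xi,\widetilde M,t)$, including at $t=0$. There it equals the extension of $\widetilde M$ by zero.

By Lemma~\ref{lem:poly} and the implicit function theorem, for small $t\neq0$ there are $\widetilde M\in M+\mathcal P$ and a nowhere vanishing $v\in X$ with $\mathcal G(v,\widetilde M_t)=0$. Fix these, and extend $v$ homogeneously of degree $\lambda$. By \ref{F1}, the Fourier transforms of $v$ and $\sigma=J_p(v)$ are locally integrable, and
\[
\widehat v(\xi)\in\operatorname{im}\A[\xi],\qquad\widehat\sigma(\xi)\perp\operatorname{im}\A[\xi].
\]
So $\A^*\sigma=0$ in $\mathscr D'(\R^n)$.

The inverse Fourier transform of $(\A[\xi]^\dagger\widehat v)\otimes\xi$ is curl-free and homogeneous of degree $\lambda$, with angular part in $X$. It is therefore the gradient of a map $u$ with $\A u=v$. We have $|Du|\simeq|x|^\lambda$, and $u\in\sobo^{1,p}_\loc(\R^n)$ because $p\lambda>-n$. Thus $u$ solves \eqref{eq:EL}.

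Away from the origin, $Du$ is H\"older continuous and nonzero, so $u$ is smooth there by Schauder theory. If $n>p+s$, then $\lambda<-1$. Up to a constant, $u$ is then nonzero and homogeneous of negative degree, hence unbounded.
\end{proof}

For $\mu>0$ we use the following classical theorem \cite{K,LMO}. Let $L$ be a second order elliptic system on the cylinder $\R\times\Sp^{n-1}$, with smooth coefficients independent of $\tau\in\R$. Then, for all $\delta$ outside a discrete set,
\[
L\colon e^{-\delta\tau}\sobo^{j+2,2}\to e^{-\delta\tau}\sobo^{j,2}
\]
is an isomorphism for every $j\geq0$.

\begin{proof}[Proof of Theorem~\ref{thm:sing}, case $\mu>0$]
Let $\A$ and $u_*$ be the operator and the solution just constructed. Write $x=e^{-\tau}\theta$ and $u=u_*+|x|^{1+\lambda}w(\tau,\theta)$. After multiplication by $|x|^{1-\gamma}$, equation \eqref{eq:EL} reads
\[
Lw+\mathcal N(\theta,\mu^2e^{2\lambda\tau},w,Dw,D^2w)=0.
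\]
Here $L$ is the linearisation at $w=0$ and $\mu=0$. It is elliptic, and by homogeneity its coefficients do not depend on $\tau$. The function $\mathcal N$ is smooth for small values of its last four arguments. It vanishes, together with its derivatives in $(w,Dw,D^2w)$, when these four arguments are zero.

Choose an admissible $\delta\in(0,-2\lambda)$ and $j>n$. Let $\chi(\tau)$ be smooth, with $\chi=0$ for $\tau\leq-2$ and $\chi=1$ for $\tau\geq-1$. The map $(w,\mu^2)\mapsto Lw+\chi\mathcal N$ is of class $\hold^1$ from a neighbourhood of the origin in $e^{-\delta\tau}\sobo^{j+2,2}\times\R$ to $e^{-\delta\tau}\sobo^{j,2}$. Its derivative in $w$ at the origin is $L$. So for small $\mu>0$ it has a small zero $w$.

The resulting $u$ solves \eqref{eq:EL} in the punctured unit ball and is smooth there. It satisfies $|Du|\simeq|x|^\lambda$ and $u-u_*=o(|x|^{1+\lambda})$. The stress is $O(|x|^\gamma)$ with $\gamma>1-n$, so the equation also holds across the origin. Multiplying $u$ by a constant gives any prescribed $\mu>0$.
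\end{proof}

\section{Examples and extensions}\label{sec:ex}
\subsection{Examples}
\begin{enumerate}
\item \emph{Elasticity.} Let $\mathbb C$ be positive definite on symmetric matrices, and $\A=\mathbb C^{1/2}\varepsilon$. For $n=3$ and $\mu>0$, Theorem~\ref{thm:reg} gives
\[
\dim_{\mathscr H}\Sigma\leq2-p\quad(p<2),\qquad\dim_{\mathscr H}\Sigma\leq\frac{p-2}{p-1}\quad(p>2),
\]
in place of the bound $\dim_{\mathscr H}\Sigma<1$ from \cite{CFI}. For $\mathbb C=\mathrm{Id}$, $\mu=0$ and $p<2$, pure bending $u=(x_1x_2,-x_1^2/2,0)$ solves \eqref{eq:EL}. Since $|\varepsilon(u)|=|x_2|$, Theorem~\ref{thm:reg}(a) fails for it at $s=s_p$.

\item \emph{Antiplane shear.} Let $Q$ and $u$ be as in Theorem~\ref{thm:sing}. On symmetric block matrices over $\R^n\times\R^N$, define $\langle\mathbb Cz,z\rangle=|z_{11}|^2+|z_{22}|^2+Q(2z_{21})$. The stress of the displacement $(x,y)\mapsto(0,u(x))$ has only off-diagonal blocks and does not depend on $y$. It is divergence-free by the equation for $u$. So for every $p\neq2$ and $\mu\geq0$, the energies of \cite{CFI} have non-Lipschitz minimisers, in a suitable dimension and for a suitable $\mathbb C$.

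\item \emph{The $p$-Stokes system.} Solenoidal fields are locally divergences of skew-symmetric matrix fields. On the latter, $\A=\varepsilon\circ\operatorname{div}$ has constant rank $n-1$. So Theorem~\ref{thm:reg} applies to $\varepsilon(u)$ whenever
\[
\operatorname{div}\big((\mu^2+|\varepsilon(u)|^2)^{\frac{p-2}2}\varepsilon(u)\big)=\nabla\pi,\qquad\operatorname{div}u=0.
\]
For $n=3$ and $p<2$, we get $\varepsilon(u)\in\lebe^r_\loc$ for all $r<3p/(2-p)$, where \eqref{eq:classical} gives $r=3p$. For $\mu=0$ and $p>2$, plane Poiseuille flow $u=(|x_2|^{p'},0,0)$ shows that Theorem~\ref{thm:reg}(a) fails at $s=s_p$.

\item \emph{The full gradient.} For $p$-harmonic maps, $Du$ is locally bounded \cite{U,AF}. If $p<2$, Theorem~\ref{thm:reg}(a) therefore gives $u\in\sobo^{2,s}_\loc$ for all $s<p+1$, with a range independent of the dimension. For comparison, see \cite{IM} for the plane, \cite{MRS} for $p$ close to $2$, and \cite{DPZZ} for exponents slightly above $2$.
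\end{enumerate}

\subsection{Extensions}
Parts (a) and (b) of Theorem~\ref{thm:reg} remain true if the right-hand side of \eqref{eq:EL} is replaced by $\A^*g$ with $g\in\sobo^{2,p'}_\loc(\Omega;W)$. Indeed, one applies Lemma~\ref{lem:comm} to the difference of the stress and $g$. For a cut-off $\zeta$, the second differences of the projection of $\zeta g$ are $O(|h|^2)$ in $\lebe^{p'}$. Hence \eqref{eq:Bbound} still holds, and the rest of the proof is unchanged.

\section{Appendix}
The following criterion is of the usual blow-up type; compare \cite{CFI,LR}. We include a proof in the form needed above.

\begin{lemma}\label{lem:eps}
Let $1<p<2$, and let $v\in\lebe^p_\loc$ solve \eqref{eq:system} under condition \eqref{eq:orth}. If $z_0\neq0$ and $\fint_{\ball(x_0,r)}|v-z_0|^p\to0$ as $r\to0$, then $v$ is H\"older continuous near $x_0$.
\end{lemma}
\begin{proof}
Write $J=J_p$, $e(y,z)=\langle J(y)-J(z),y-z\rangle$ and $\mathcal U=\{|z-z_0|\leq|z_0|/2\}$. By \eqref{eq:mono}, uniformly for $z\in\mathcal U$,
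\begin{equation}\label{eq:e}
e(y,z)\simeq\min\{|y-z|^2,|y-z|^p\}\simeq|J(y)-J(z)|^2+|J(y)-J(z)|^{p'}.
\end{equation}
Put $E(x,r,z)=\fint_{\ball(x,r)}e(v,z)$. We claim that there is $C_0$ with the following property. For each $\theta\in(0,\frac14)$, if $z\in\mathcal U$ and $E=E(x,r,z)$ is small enough, then some $z'$ satisfies
\begin{equation}\label{eq:decay}
|z'-z|^2\leq C_0E,\qquad E(x,\theta r,z')\leq C_0\theta^2E.
\end{equation}

Suppose that this fails for some $C_0$ and $\theta$. After rescaling, there are solutions $v_j=z_j+\epsilon_jw_j$ on $\ball(0,1)$ that violate \eqref{eq:decay}, with excess $\epsilon_j^2\to0$ and $z_j\to z\in\mathcal U$. Write $J(v_j)=J(z_j)+\epsilon_j\tau_j$. Split $w_j=w_j'+w_j''$, where $w_j''$ is the part on $\{\epsilon_j|w_j|>1\}$. By \eqref{eq:e},
\[
\|w_j'\|_2+\|\tau_j\|_2\lesssim1,\qquad\|w_j''\|_b\lesssim\epsilon_j^{\frac2b-1}\quad(1\leq b\leq p),\qquad\|\tau_j\|_{p'}\lesssim\epsilon_j^{\frac2{p'}-1}.
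\]
Along a subsequence, $w_j'\rightharpoonup w$ and $\tau_j\rightharpoonup\tau$ in $\lebe^2$. Since $|\tau_j-DJ(z_j)w_j|\lesssim\epsilon_j|w_j'|^2+|w_j''|$, we have $\tau=DJ(z)w$.

Thus $\mathscr Aw=0$ and $\mathscr B(DJ(z)w)=0$. By \eqref{eq:orth} and the positivity of $DJ(z)$, this constant coefficient system has injective symbol. Interior estimates give $|w(0)|+\sup_{\ball(0,1/2)}|Dw|\leq C$, with $C$ independent of $C_0$ and $\theta$.

Let $\zeta\in\hold_c^\infty(\ball(0,2\theta);[0,1])$ equal $1$ on $\ball(0,\theta)$. By \eqref{eq:split} and Lemma~\ref{lem:comm},
\[
\int\zeta^2\langle w_j,\tau_j\rangle=\int\langle Sw_j,\tau_j\rangle,
\]
and the same identity holds for $(w,\tau)$. Here $S$ is a fixed operator, bounded from $\lebe^b$ to $\sobo^{1,b}$ on the unit ball for every $1<b<\infty$. By compactness, $\int\langle Sw_j',\tau_j\rangle\to\int\langle Sw,\tau\rangle$. For $b<p$ close to $p$, Sobolev's embedding gives
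\[
\Big|\int\langle Sw_j'',\tau_j\rangle\Big|\lesssim\|w_j''\|_b\|\tau_j\|_{p'}\lesssim\epsilon_j^{\frac2b-\frac2p}\to0.
\]
With $z_j'=z_j+\epsilon_jw(0)$, it follows that
\[
\epsilon_j^{-2}\int\zeta^2e(v_j,z_j')\to\int\zeta^2\big\langle DJ(z)(w-w(0)),w-w(0)\big\rangle\leq C\theta^{n+2}.
\]
This is a contradiction if $C_0$ is large, and the claim is proved.

Fix $\theta$ with $C_0\theta\leq1$. For small $r$, the excess $E(x,r,z_0)$ is as small as we wish, uniformly for $x$ near $x_0$. Iterating \eqref{eq:decay} gives points $z_i\in\mathcal U$ with $E(x,\theta^ir,z_i)\lesssim\theta^i$. By \eqref{eq:e}, $\fint_{\ball(x,\theta^ir)}|v-z_i|\lesssim\theta^{i/2}$. Campanato's criterion completes the proof.
\end{proof}

\end{document}
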